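\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\ps}{\mathfrak{p}}
\newcommand{\qs}{\mathfrak{q}}
\newcommand{\cyc}{\chi_{\mathrm{cyc}}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\nrd}{nrd}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Ad}{Ad}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
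\newtheorem{exmp}[thm]{Example}
\newtheorem{nota}[thm]{Notation}
\numberwithin{equation}{section}

\title{Hilbert modular forms of partial weight one over $\QQ(\sqrt{5})$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Hilbert modular group of $\QQ(\sqrt5)$ has no non-zero modular form of weight $(k,1)$ for any $k\ge2$. In level $\sqrt5$ with quadratic character, we prove that all forms of these weights have complex multiplication, and we find the dimension for every $k$.
\end{abstract}

\maketitle

\section{Introduction}

The weight of a Hilbert modular form over a real quadratic field is a pair of integers $(k_1,k_2)$, and a basic problem is to find the dimension of the space of cusp forms of each weight. When both entries are at least $2$, this can be done with the trace formula or the Riemann--Roch theorem. In weight $(1,1)$ the eigenforms give rise to Artin representations \cite{RT}. The remaining positive weights are, up to symmetry, the pairs $(k,1)$ with $k\ge2$, and forms of such a weight are said to have \emph{partial weight one}. Neither approach applies to them. They are not in the discrete series at infinity, and their Galois representations, constructed by Jarvis \cite{Jar}, have infinite image.

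Hecke characters of CM extensions give examples, the forms with complex multiplication (CM). For a long time no other examples were known, until Moy and Specter \cite{MS} found one of weight $(5,1)$ and level $14$ over $\QQ(\sqrt5)$. Their algorithm works with $q$-expansions and treats one weight and one level at a time, so it cannot determine the dimension as a function of $k$. To our knowledge this function was unknown even for the full Hilbert modular group of $\QQ(\sqrt5)$, whose forms of parallel weight were described by Gundlach \cite{Gun} in 1963.

Here we determine it for that group, and also in level $\sqrt5$ with quadratic character. Let $\OO$ be the ring of integers of $\QQ(\sqrt5)$ and let $\chi$ be the quadratic character of $(\OO/\sqrt5)^\times$.

\begin{thm*}
Let $k\ge2$. Then $S_{(k,1)}(\SL_2(\OO))=0$, and
\[
\dim S_{(k,1)}(\Gamma_0(\sqrt5),\chi)=\begin{cases}1&\text{if }k\equiv1\bmod 10,\\0&\text{otherwise.}\end{cases}
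\]
When it is non-zero, the second space is spanned by a form with CM by $\QQ(\zeta_5)$.
\end{thm*}

Every form of non-parallel weight is cuspidal, so this supplies the missing weights in the dimension formula for modular forms on $\SL_2(\OO)$. The problem for arbitrary fields and levels remains open.

The proof rests on two estimates of $5$-adic valuations, neither of which depends on the weight. The first concerns the matrices of Hecke operators on a definite quaternion algebra. It shows that the Galois representation of an eigenform is trivial modulo $5^{3/4}$ over $\QQ(\zeta_5)$. The second concerns the Sen operator, which we write as a series in the logarithms of three generators of the relevant Galois group. In partial weight one, a component of this operator vanishes. The terms of least valuation in the resulting equation then express two of the logarithms in terms of the third, so that all three commute.

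Congruences for Hecke eigenvalues that hold in all weights go back to Hatada \cite{Hat}. Our choice of generators follows Boston \cite{Bos}, and our series is obtained by keeping track of denominators in the method of Tate and Sen \cite{Tat,Sen}. Calegari and Mazur \cite{CM} used the first order variation of Hodge--Tate weights in a global deformation space to restrict its classical points. We need estimates to all orders, valid on a region that contains the eigenforms of every weight.

\section{Background}

We first fix normalizations and collect what we need about Galois representations.

\begin{nota}
\begin{itemize}
\item Let $F=\QQ(\sqrt5)$, $\ps=(\sqrt5)$ and $\varepsilon=(1+\sqrt5)/2$. The narrow class number of $F$ is one, its totally positive units are the powers of $\varepsilon^2$, and $\lambda_0=\varepsilon\sqrt5$ is a totally positive generator of $\ps$.
\item Let $M=\QQ(\zeta_5)$, which has class number one, and let $\chi_M$ be the quadratic character of $M/F$. Its conductor is $\ps$.
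\item Let $K=\QQ_5(\sqrt5)$ and $L=\QQ_5(\zeta_5)$. Choose $\varpi\in L$ with $\varpi^4=-5$. The valuation $v$ on $\CC_5$ has $v(5)=1$. We write $E$ for a sufficiently large finite extension of $L$, used as a field of coefficients.
\item We fix an isomorphism $\CC\cong\overline{\QQ}_5$. The two real embeddings of $F$ then give the two embeddings of $K$. We write them as $x\mapsto x_1$ and $x\mapsto x_2$, and put $Nx=x_1x_2$.
\item Let $\omega$ be the Teichm\"uller character of $\OO_K^\times$, so that $\chi=\omega^2$ and $Nx\equiv\chi(x)\bmod5$. The cyclotomic character $\cyc$ has Hodge--Tate weight $1$.
\end{itemize}
\end{nota}

\begin{defn}
Let $\psi\in\{1,\chi\}$. We write $S_{(k_1,k_2)}(\ps,\psi)$ for the space of cusp forms with
\[
f(\gamma z)=\psi(d)(c_1z_1+d_1)^{k_1}(c_2z_2+d_2)^{k_2}f(z)\qquad\text{for }\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\Gamma_0(\ps)\subset\SL_2(\OO),
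\]
and $S_{(k_1,k_2)}(1)$ for the space of cusp forms on $\SL_2(\OO)$. Put $\kappa(x)=\psi(x)x_1^{k_1}x_2^{k_2}$. For a totally positive prime element $\lambda\notin\ps$, the operators $T_\lambda$ and $U$ act on Fourier coefficients by
\[
T_\lambda:\ c(\xi)\mapsto c(\lambda\xi)+\kappa(\lambda)(N\lambda)^{-1}c(\xi/\lambda),\qquad U:\ c(\xi)\mapsto c(\lambda_0\xi).
\]
\end{defn}

Taking $\gamma=-1$ shows that these spaces vanish unless $k_1+k_2$ is even. We therefore assume from now on that $k_1$ and $k_2$ are odd. Choose a power $\mu$ of $\omega$ with $\mu^2=\psi\chi$, and put
\[
\nu(x)=\mu(x)\,x_1^{(k_1-1)/2}x_2^{(k_2-1)/2},\qquad\text{so that }\kappa=\chi\cdot N\cdot\nu^2 .
\]
Since $\chi(u)=Nu$ for $u\in\OO^\times$, each form extends to an automorphic form on $\GL_2(\mathbb{A}_F)$ with central character $\chi_M$, on which the Iwahori subgroup at $\ps$ acts by $\psi(d)\mu(\det)$. An eigenform $f$ for the $T_\lambda$ generates a unitary cuspidal representation $\pi_f$. If $T_\lambda f=\nu(\lambda)a_\qs f$ with $\qs=(\lambda)$, then the Satake parameters of $\pi_f$ at $\qs$ are the roots of
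\begin{equation}\label{eq:hecke}
X^2-a_\qs X+\chi_M(\qs).
\end{equation}
We say that a continuous two-dimensional representation of $G_F$ is \emph{attached to $f$} if at every prime $\qs\ne\ps$ it is unramified and geometric Frobenius has characteristic polynomial \eqref{eq:hecke}. If also $Uf=\alpha f$ with $\alpha\neq0$, we define a character $\delta_f$ of $K^\times$ by
\[
\delta_f|_{\OO_K^\times}=\nu,\qquad \delta_f(\lambda_0)=\alpha .
\]
All of this depends on $\mu$, which we omit from the notation.

We recall three facts from the theory of newforms.
\begin{itemize}
\item If $f$ is an eigenform of level one, then $\pi_{f,\ps}$ is a twist of an unramified principal series. The operator $U$ acts on the span of $f(z)$ and $f(\lambda_0z)$ by a non-scalar matrix whose determinant has valuation $(k_1+k_2-2)/2$. Its eigenvectors are the \emph{stabilizations} of $f$.
\item On a newform in $S_{(k_1,k_2)}(\ps,1)$, the eigenvalue of $U$ has valuation $(k_1+k_2-4)/4$.
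\item Every eigenform $f\in S_{(k_1,k_2)}(\ps,\chi)$ is new and has a non-zero $U$-eigenvalue. Conjugating its Fourier coefficients gives an eigenform $\bar f$ in the same space, whose $T_\lambda$-eigenvalue is $\chi(\lambda)$ times that of $f$.
\end{itemize}

For a representation $\rho$ of $G_F$, let $D(\rho)$ be the $(\varphi,\Gamma)$-module of $\rho|_{G_K}$ over the Robba ring $\RR$. We use the conventions of \cite{KPX} for the rank one modules $\RR(\delta)$.

\begin{prop}\label{regular}
Let $g$ be a stabilization of a level one eigenform with odd weights $k_1,k_2\ge3$. There is an irreducible representation $\rho_g$ attached to $g$. It is de Rham at $\ps$, with weights $\pm(k_i-1)/2$ at the $i$-th embedding, and $H^0(D(\rho_g)(\delta_g^{-1}))\ne0$.
\end{prop}

\begin{proof}
Up to a Tate twist, $\rho_g$ is the representation of \cite{Tay}. By \cite{Ski} it is de Rham with these weights, and its Weil--Deligne representation at $\ps$ corresponds to $\pi_{g,\ps}$. The smooth part of $\delta_g$ is one of the two characters of this principal series. Hence $D_{\rm cris}(D(\rho_g)(\delta_g^{-1}))$ has a non-zero vector fixed by $\varphi$. All weights of $D(\rho_g)(\delta_g^{-1})$ are non-positive, so $D_{\rm cris}$ is its space of $\Gamma$-invariants.
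\end{proof}

Forms of partial weight one are limits of the forms in Proposition \ref{regular}, in the following sense.

\begin{prop}\label{family}
Let $k\ge3$ be odd and let $f\in S_{(k,1)}(\ps,\psi)$ be an eigenform with $Uf=\alpha f$ and $\alpha\ne0$. There is an absolutely irreducible representation $\rho_f$ attached to $f$, and both of its Sen weights at the second embedding are $0$. Moreover, there are a reduced affinoid $X=\Sp A$, a point $x\in X$, and continuous homomorphisms $\rho_A:G_F\to\GL_2(A)$ and $\delta_A:K^\times\to A^\times$ with the following properties.
\begin{enumerate}
\item The pair $(\rho_A,\delta_A)$ specializes at $x$ to $(\rho_f,\delta_f)$.
\item The points at which it specializes to some $(\rho_g,\delta_g)$, with $g$ as in Proposition \ref{regular}, are Zariski dense and meet every neighbourhood of $x$.
\item Suppose that some $f'\in S_{(k,1)}(\ps,\psi)$ has the same $T_\lambda$-eigenvalues as $f$ and satisfies $Uf'=\alpha(f'+f)$. Then there is a map $A\to E[\epsilon]/(\epsilon^2)$, supported at $x$, under which $\rho_A$ becomes the constant deformation of $\rho_f$, and $\delta_A$ becomes $\delta_f$ times the unramified character $\lambda_0\mapsto1+\epsilon$.
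\end{enumerate}
\end{prop}

\begin{proof}
Write $\langle\cdot\rangle$ for the projection to principal units. For $s$ in a small disc about $0$, put
\[
\nu_s(x)=\nu(x)\langle x_1x_2^2\rangle^s,\qquad\kappa_s=\chi\cdot N\cdot\nu_s^2 .
\]
For an integer $s\ge0$, these are the characters belonging to the weight $(k+2s,1+4s)$ and the nebentypus $\psi\chi^s$.

We use two results on overconvergent forms, both of which allow the prime to ramify. First, the construction of Andreatta--Iovita--Pilloni \cite{AIP} gives, for $h\geq v(\alpha)$, a closed disc $\Sp R$ about $0$ and a finite free $R$-module $\mathcal M$ with commuting operators $T_\lambda$ and $U$. The fibre $\mathcal M_s$ is the space of overconvergent cusp forms of weight $\kappa_s$, tame level one and slope at most $h$. For integers $s\geq 0$ it contains the classical forms of slope at most $h$. As usual, tame level one is reached by taking invariants from an auxiliary principal level. Second, by Bijakowski's theorem \cite{Bij}, $\mathcal M_s$ consists of classical forms when $\psi\chi^s=1$ and both weights are large compared with $h$. Call such an integer $s$ \emph{good}. The good integers accumulate at $0$.

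By the facts recalled above, for large good $s$ the space $\mathcal M_s$ contains no newforms, and only one eigenvalue of $U$ on each two-dimensional old space has valuation at most $h$. So $\mathcal M_s$ has a basis of stabilizations of level one eigenforms. Let $A\subset\End_R(\mathcal M)$ be the $R$-algebra generated by $U$ and the $T_\lambda$. A nilpotent element of $A$ vanishes on infinitely many fibres, so $A$ is reduced. It is also finite and flat over $R$. Hence the points above large good integers are Zariski dense, and they accumulate at the point $x$ defined by $f$. The traces of the $\rho_g$ interpolate to a continuous pseudocharacter with values in $A$, which takes the value $\nu_s(\lambda)^{-1}T_\lambda$ on Frobenius at $(\lambda)$ \cite[\S7]{Che}. Specializing at $x$ gives a semisimple representation $\rho_f$ attached to $f$.

The element $\varepsilon^2$ topologically generates the norm one subgroup of $\OO_K^\times$, since $\varepsilon^2=-1+\lambda_0$. By class field theory, every character of $G_F$ that is unramified at the primes other than $\ps$ therefore factors through $\cyc$. If $\rho_f$ were reducible, $a_\qs$ would depend only on $N\qs$. By strong multiplicity one, $\pi_f$ would then be invariant under $\Gal(F/\QQ)$, which is impossible as $k\ne1$. So $\rho_f$ is absolutely irreducible.

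It follows that the pseudocharacter is the trace of a representation $\rho_A$ on a neighbourhood of $x$ (see \cite[\S\S1.4, 4.3]{BC}). We shrink the disc and replace $\Sp A$ by the connected component of $x$. Define $\delta_A$ to be $\nu_s$ on $\OO_K^\times$ and $U$ on $\lambda_0$. This gives (1) and (2). The Sen polynomial varies analytically \cite{Sen2}, so the Sen weights at the second embedding are $\pm2s$ throughout $X$, and they vanish at $x$.

For (3), let $A$ act on the span of $f$ and $f'$. Then $U$ acts as $\alpha(1+\epsilon)$, while $R$ and the $T_\lambda$ act by scalars. So the resulting deformation of $\rho_f$ has constant trace, and it is constant because $\rho_f$ is absolutely irreducible.
\end{proof}

The next proof uses both refinements of a form of irregular weight, as Jorza does for Siegel forms \cite{Jor}. For a repeated eigenvalue we adapt the argument of \cite[\S3.4]{BC}.

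\begin{prop}\label{HT}
Let $k\ge3$ be odd and let $f$ be an eigenform in $S_{(k,1)}(1)$ or $S_{(k,1)}(\ps,\chi)$. Then $\rho_f|_{G_K}$ is de Rham. In particular it is Hodge--Tate, with weights $0,0$ at the second embedding.
\end{prop}

\begin{proof}
Put $D=D(\rho_f)$. Apply Proposition \ref{family} to $f$, or in level one to a stabilization of $f$, and let $\delta$ be the specialization of $\delta_A$ at $x$. By \cite[\S4.4]{KPX}, the cohomology of $D(\rho_A)(\delta_A^{-1})$ is computed, compatibly with base change, by a complex $C^0\to C^1\to C^2$ of finite projective $A$-modules. Let $\mathcal N$ be the cokernel of the transpose of the first map. For every quotient $B$ of $A$ we have
\begin{equation}\label{eq:H0}
H^0\big(D(\rho_B)(\delta_B^{-1})\big)=\Hom_A(\mathcal N,B).
\end{equation}
By Propositions \ref{regular} and \ref{family}(2), the support of $\mathcal N$ is all of $X$. So there is a non-zero map $\RR(\delta)\to D$.

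Suppose first that $f$ has character $\chi$. The form $\bar f$, with $\mu$ replaced by $\mu\chi$, has the same Galois representation. We get a second non-zero map $\RR(\delta')\to D$, with $\delta'/\delta=\chi$ on $\OO_K^\times$. If $f$ has level one and $U$ has distinct eigenvalues on the old space, we get such a map with $\delta'/\delta$ unramified and non-trivial. In both cases $\delta'/\delta$ is not of the form $x_1^ax_2^b$. A non-zero submodule of a rank one module differs from it by a character of that form, and the two agree after inverting Fontaine's element $t$ \cite[\S6.2]{KPX}. Thus the two images have different saturations. Applying the same fact to $\det D$ gives
\[
D[1/t]=\RR(\delta)[1/t]\oplus\RR(\delta')[1/t].
\]
The characters $\delta$ and $\delta'$ are locally algebraic, so $D$ is de Rham.

It remains to treat level one with a repeated eigenvalue. As $U$ is not scalar, Proposition \ref{family}(3) applies. Put $D'=D(\delta^{-1})$. We claim that $\dim_E(D')^\Gamma\ge2$. This is clear if $\dim H^0(D')\ge2$. Otherwise $\mathcal N$ is cyclic near $x$. It has full support and $A$ is reduced, so it is free of rank one near $x$. Taking $B=E[\epsilon]/(\epsilon^2)$ in \eqref{eq:H0}, we find $e_0,e_1\in(D')^\Gamma$ with $e_0\ne0$ and
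\[
\varphi(e_0+\epsilon e_1)=(1+\epsilon)(e_0+\epsilon e_1).
\]
Then $\varphi e_0=e_0$ and $\varphi e_1=e_1+e_0$, so $e_0$ and $e_1$ are independent. This proves the claim. Since $K/\QQ_5$ is totally ramified and $D'$ has rank two, $D'$ is crystalline. Hence $D$ is de Rham.
\end{proof}

\section{Dimensions}

We now prove a congruence that holds in all weights. We compute the Hecke operators on the icosian ring, as Demb\'el\'e does in \cite{Dem}; see also \cite{Bir}, where this description is used to estimate $U_2$ uniformly in the weight.

\begin{nota}
Let $\mathbb{B}$ be the quaternion algebra over $F$ ramified exactly at the two real places, and let $\mathbb{I}$ be its maximal order of icosians. Every right ideal of $\mathbb{I}$ is principal, and the group $\mathbb{I}^1$ of elements of reduced norm one is the binary icosahedral group, of order $120$ \cite{Dem}. Fix an isomorphism $\mathbb{I}\otimes_\OO\OO_K\cong M_2(\OO_K)$. For a matrix $Y$ over $K$, let $Y'$ be its conjugate over $\QQ_5$.
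\end{nota}

Since $v(\sqrt5)>1/4$, the group $1+\sqrt5M_2(\OO_K)$ is torsion-free. Comparing orders, we see that reduction modulo $\ps$ is an isomorphism $\mathbb{I}^1\to\SL_2(\FF_5)$.

\begin{prop}\label{cong}
Let $g$ be as in Proposition \ref{regular}. Then $v(\tr\rho_g(\sigma)-2)\ge3/2$ for all $\sigma\in G_M$.
\end{prop}

\begin{proof}
By the Chebotarev density theorem, it suffices to prove that $v(a_\qs-2)\ge3/2$ for the primes $\qs$ that split in $M$. A totally positive generator of such a prime is $\pm1$ modulo $\ps$. As $\varepsilon^2\equiv-1$, we can choose one with $\lambda\equiv1\bmod\ps$. Put
\[
S=\{\beta\in\mathbb{I}:\nrd\beta=\lambda,\ \beta\equiv1\bmod\ps\}.
\]
Each right ideal of reduced norm $\qs$ has exactly one generator in $S$, so $\#S=N\lambda+1$.

The representation $\pi_g$ has a vector fixed by the principal congruence subgroup $U(\ps)$. By the Jacquet--Langlands correspondence, $\sqrt{N\lambda}\,a_\qs$ is an eigenvalue of the Hecke operator at $\qs$ on the $\mathbb{B}^\times$-equivariant functions
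\[
\phi:\widehat{\mathbb{B}}^\times/U(\ps)\longrightarrow\bigotimes_{i=1,2}\Sym^{k_i-2}\otimes\nrd^{1-k_i/2}.
\]
We have $\widehat{\mathbb{B}}^\times=\mathbb{B}^\times\widehat{\mathbb{I}}^\times$, so after translating an eigenfunction by $\GL_2(\OO_K)$ we may assume that $\phi(1)\ne0$. The Hecke operator sends $\phi$ to a function whose value at $1$ is $\sum_{\beta\in S}\beta\,\phi(1)$. Hence $\sqrt{\lambda_1}\sqrt{\lambda_2}\,a_\qs$ is an eigenvalue of
\[
T=\sum_{\beta\in S}\Sym^{k_1-2}\big(\beta/\sqrt{\lambda_1}\big)\otimes\Sym^{k_2-2}\big(\beta'/\sqrt{\lambda_2}\big).
\]
As the $k_i$ are odd, this statement does not depend on the signs of the square roots. We take the ones that are $1$ modulo $\sqrt5$.

Write $\beta/\sqrt{\lambda_1}=\exp(\sqrt5\,Y_\beta)$ with $Y_\beta\in\mathfrak{sl}_2(\OO_K)$. The corresponding term of $T$ is $\exp(\sqrt5\,Z_\beta)$, where $Z_\beta=Y_\beta\otimes1-1\otimes Y'_\beta$ acts through the Lie algebra and so has an integral matrix in the monomial basis. Quaternion conjugation preserves $S$ and changes the sign of $Y_\beta$. Therefore
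\begin{equation}\label{eq:T}
T=\sum_{n\ge0}\frac{5^n}{(2n)!}\sum_{\beta\in S}Z_\beta^{2n}\equiv N\lambda+1+\frac52\sum_{\beta\in S}Z_\beta^2\pmod{25}.
\end{equation}

The set $S$ is also stable under conjugation by $\mathbb{I}^1$. So the tensor $\sum_\beta Y_\beta\otimes Y'_\beta\in\mathfrak{sl}_2(K)^{\otimes2}$ is fixed by $\Ad(u)\otimes\Ad(u')$ for all $u\in\mathbb{I}^1$. These two representations of $\mathbb{I}^1$ are irreducible and self-dual. They are not isomorphic, because an element of order $5$ has trace $(1+\sqrt5)/2$ in one and $(1-\sqrt5)/2$ in the other. Hence the tensor is zero.

Now $Y'_\beta\equiv Y_\beta\bmod\sqrt5$, so $\sum_\beta Y_\beta\otimes Y_\beta$ and $\sum_\beta Y'_\beta\otimes Y'_\beta$ vanish modulo $\sqrt5$. It follows that $\sum_\beta Z_\beta^2\equiv0\bmod\sqrt5$, and \eqref{eq:T} gives $T\equiv N\lambda+1\bmod5\sqrt5$. Put $y=\sqrt{\lambda_1}\sqrt{\lambda_2}\in1+5\ZZ_5$. Then $a_\qs\equiv y+y^{-1}\equiv2\bmod5\sqrt5$.
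\end{proof}

\begin{cor}\label{lattice}
Let $f$ be as in Proposition \ref{HT}. In a suitable basis, $\rho_f(G_M)\subset1+\varpi^3M_2(\OO_E)$.
\end{cor}

\begin{proof}
By Proposition \ref{family}(2), the congruence of Proposition \ref{cong} also holds for $\rho_f$. For $\sigma\in G_M$ put $y_\sigma=\varpi^{-3}(\rho_f(\sigma)-1)$. Since $\det\rho_f(\sigma)=1$, we have
\[
\varpi^6\det y_\sigma=2-\tr\rho_f(\sigma),\qquad
\varpi^6\tr(y_\sigma y_\tau)=\tr\rho_f(\sigma\tau)-\tr\rho_f(\sigma)-\tr\rho_f(\tau)+2 .
\]
As $v(\varpi^6)=3/2$, the numbers $\tr y_\sigma$, $\det y_\sigma$ and $\tr(y_\sigma y_\tau)$ are integral.

By compactness, the $\OO_E$-span of the $y_\sigma$ is generated by finitely many of them, say $y_1,\dots,y_m$. The identities
\[
y^2=\tr(y)y-\det y,\qquad yz+zy=\tr(y)z+\tr(z)y+\tr(yz)-\tr(y)\tr(z)
\]
show that the $\OO_E$-algebra they generate is spanned by the products $y_{i_1}\cdots y_{i_r}$ with $i_1<\dots<i_r$. It is therefore a finite $\OO_E$-module, and it stabilizes a lattice.
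\end{proof}

Before going further, let us find the CM forms.

\begin{exmp}\label{CMforms}
Let $k\ge3$ be odd and take $\mu=1$. The normalized eigenforms in $S_{(k,1)}(\ps,\chi)$ correspond to the cuspidal representations of weight $(k,1)$, conductor $\ps$ and central character $\chi_M$. Suppose that one of these is induced from a Hecke character $\Xi$ of $M$. The discriminant of $M/F$ is $\ps$, so $\Xi$ is unramified. After replacing $\Xi$ by its conjugate if necessary, its components at the two complex places are $(z/|z|)^{k-1}$ and $1$.

Since $M$ has class number one, there is at most one such character. It exists exactly when this infinity type is trivial on $\OO_M^\times=\langle-1,\zeta_5,\varepsilon\rangle$, that is, when $k\equiv1\bmod10$. In that case $\Xi$ is trivial on $\mathbb{A}_F^\times$ and differs from its conjugate, so it does induce an eigenform in $S_{(k,1)}(\ps,\chi)$.
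\end{exmp}

In this example the image of $G_M$ is abelian. The next lemma says that the properties found so far leave no other possibility. Its proof occupies Section \ref{sec:proof}.

\begin{lem}\label{key}
Let $\rho:G_F\to\GL_d(E)$ be continuous and unramified at all primes other than $\ps$, with $\rho(G_M)\subset1+\varpi^3M_d(\OO_E)$. Suppose that $\rho|_{G_K}$ is Hodge--Tate, and that all its weights at one of the two embeddings of $K$ are zero. Then $\rho(G_M)$ is abelian.
\end{lem}

\begin{thm}\label{main}
Let $k\ge2$. Then $S_{(k,1)}(1)=0$. The space $S_{(k,1)}(\ps,\chi)$ is zero unless $k\equiv1\bmod10$, in which case it is spanned by the form of Example \ref{CMforms}.
\end{thm}

\begin{proof}
We may assume that $k$ is odd. Both spaces have bases of eigenforms, so let $f$ be an eigenform in one of them. By Proposition \ref{HT}, Corollary \ref{lattice} and Lemma \ref{key}, the group $\rho_f(G_M)$ is abelian. Since $\rho_f$ is absolutely irreducible, it is induced from $G_M$, and so $\rho_f\cong\rho_f\otimes\chi_M$. Strong multiplicity one gives $\pi_f\cong\pi_f\otimes\chi_M$.

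The ratio of the two characters of the principal series $\pi_{f,\ps}$ is therefore $\chi_{M,\ps}$, which is ramified. So $f$ cannot have level one. By \cite{LL}, a cuspidal representation that is isomorphic to its twist by $\chi_M$ is induced from a Hecke character of $M$. Example \ref{CMforms} now completes the proof.
\end{proof}

\section{Proof of Lemma \ref{key}}\label{sec:proof}

We construct one non-commutative power series that gives the Sen operator of every representation satisfying the congruence in the lemma. We bound the valuations of all its coefficients, and then compute two of them exactly.

Let $\Omega$ be the maximal pro-$5$ extension of $M$ unramified outside $5$. Put $P=\Gal(\Omega/M)$, and let $c\in\Gal(\Omega/F)$ be a complex conjugation.

\begin{prop}\label{free}
The group $P$ is a free pro-$5$ group on three generators $g_0,g_1,g_2$ with $cg_0c=g_0$ and $cg_ic=g_i^{-1}$ for $i=1,2$.
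\end{prop}

\begin{proof}
The field $M$ contains $\zeta_5$, has class number one and has a single prime above $5$. Hence the Picard and Brauer groups of $\OO_M[1/5]$ vanish. The Kummer sequence then gives $H^2(P,\FF_5)=0$, so $P$ is free. It also identifies the Frattini quotient of $P$ with $\Hom(\OO_M[1/5]^\times,\langle\zeta_5\rangle)$.

Modulo fifth powers, $\OO_M[1/5]^\times$ has the basis $\zeta_5,\varepsilon,\sqrt5$. So $c$ acts on the Frattini quotient with eigenvalues $1,-1,-1$. A fixed vector lifts to a fixed element, because $c$ has order prime to $5$. If $g$ lifts an eigenvector for $-1$, then $g\,cg^{-1}c$ lifts twice that vector and is inverted by $c$.
\end{proof}

\begin{nota}
\begin{enumerate}
\item We use formal series in non-commuting variables $X_0,X_1,X_2$. For such a series $Q$, let $Q_n$ be its part of degree $n$, and let $v(Q_n)$ be the least valuation of a coefficient of $Q_n$. Galois groups act on the coefficients.
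\item Let $r:P\to\QQ_5\langle\langle X_0,X_1,X_2\rangle\rangle^\times$ be the homomorphism, continuous in each degree, with $r(g_i)=\exp X_i$. We also view $r$ as a homomorphism on $G_L$.
\item Let $L_\infty=\QQ_5(\zeta_{5^\infty})$ and $H=G_{L_\infty}$, and let $\widehat{\OO}$ be the completion of the ring of integers of $L_\infty$. Fix $\gamma\in G_L$ with $\cyc(\gamma)=6$.
\end{enumerate}
\end{nota}

The series with constant term $1$ and $v(Q_n)\ge(1-n)/4$ for $n\geq 1$ form a closed group. It contains each $\exp X_i$, since $v(n!)\le(n-1)/4$. Thus
\begin{equation}\label{eq:r}
v(r(g)_n)\ge(1-n)/4\qquad(g\in P,\ n\ge1).
\end{equation}

\begin{lem}\label{tate}
Every $y\in\widehat{\OO}$ can be written as $m+(1-\gamma)z$ with $m\in\OO_L$ and $z\in\varpi^{-1}\widehat{\OO}$.
\end{lem}

\begin{proof}
Write $y=\sum_j5^jy_j$, where each $y_j$ is a $\ZZ_5$-linear combination of roots of unity of $5$-power order. It then suffices to treat a root of unity $\xi$ of order $5^n$ with $n\ge2$. We have $\gamma^{5^{n-2}}\xi=\zeta\xi$ for a primitive fifth root of unity $\zeta$. Hence $\xi=(1-\gamma^{5^{n-2}})\big(\xi/(1-\zeta)\big)$. The result follows because $1-\gamma$ divides $1-\gamma^{5^{n-2}}$ in $\ZZ[\gamma]$ and $v(1-\zeta)=v(\varpi)$.
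\end{proof}

\begin{prop}\label{descent}
There are series $W$ over $\CC_5$ and $S$ over $L$, with constant term $1$, such that
\[
r(h)\,h(W)=W\quad(h\in H),\qquad r(\gamma)\,\gamma(W)=WS,
\]
and such that $v(W_n)\ge-n/2$ and $v(S_n)\ge1/4-n/2$ for all $n\ge1$.
\end{prop}

\begin{proof}
Choose open normal subgroups $H=H_0\supset H_1\supset\cdots$ of $H$ with trivial intersection, and let $L^{(j)}$ be the fixed field of $H_j$. By \cite[\S3.2]{Tat}, the image under the trace of the integers of $L^{(j)}$ contains the maximal ideal of the integers of $L^{(j-1)}$. So there is $y_j\in L^{(j)}$ with trace $1$ in $L^{(j-1)}$ and $v(y_j)\ge-2^{-j-2}$. The rule
\[
\mathfrak m(hH_j)=h(y_1\cdots y_j)
\]
defines a measure on $H$ of total mass $1$. Its values have valuation at least $-1/4$, and $\mathfrak m(hV)=h(\mathfrak m(V))$ for every compact open subset $V$. Put $Q=\int_Hr\,d\mathfrak m$. Then $r(h)h(Q)=Q$ for $h\in H$. By \eqref{eq:r} we have $v(Q_n)\ge-n/4$, and the same bound follows for $Q^{-1}$.

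The cocycle $g\mapsto Q^{-1}r(g)g(Q)$ on $G_L$ is trivial on the normal subgroup $H$. Its values therefore have coefficients in $\CC_5^H=\widehat{\OO}[1/5]$. Let $J$ be its value at $\gamma$. For $n\geq1$ we have $v(J_n)\ge-n/4\ge1/4-n/2$.

We now solve $J\gamma(Z)=ZS$, with $Z$ over $\widehat{\OO}[1/5]$ and $S$ over $L$, both with constant term $1$. In degree $n$ the equation reads
\[
S_n+(1-\gamma)Z_n=J_n+\sum_{i=1}^{n-1}\big(J_i\,\gamma(Z_{n-i})-Z_iS_{n-i}\big).
\]
Suppose that $v(Z_i)\ge-i/2$ and $v(S_i)\ge1/4-i/2$ for $1\le i<n$. Then the right hand side has coefficients in $\varpi^{1-2n}\widehat{\OO}$. By Lemma \ref{tate}, we can choose $S_n$ and $Z_n$ satisfying the same bounds for $i=n$. Finally, take $W=QZ$.
\end{proof}

\begin{defn}
Let $\Theta=\log(S)/\log(6)$. This is a series over $L$ without constant term, and we write its linear part as $\theta_0X_0+\theta_1X_1+\theta_2X_2$.
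\end{defn}

The part of degree $n$ of $(S-1)^j/j$ has valuation at least $j/4-n/2-v(j)\ge1/4-n/2$. As $v(\log6)=1$, we obtain
\begin{equation}\label{eq:theta}
v(\Theta_n)\ge-\frac34-\frac n2 .
\end{equation}

\begin{prop}\label{linear}
We have $v(\theta_0)=-1$, and the coefficient of $X_0^2$ in $\Theta$ is zero. After exchanging $g_1$ and $g_2$ if necessary, $v(\theta_1)=-5/4$.
\end{prop}

\begin{proof}
Let $\eta:P\to\ZZ_5$ be a continuous homomorphism, and substitute $\eta(g_i)Y$ for $X_i$, where $Y$ is a single variable. We mark the resulting series with a superscript $\eta$. They commute with each other, so taking formal logarithms in Proposition \ref{descent} gives
\[
\eta(g)Y+(g-1)\log W^\eta=\log\cyc(g)\cdot\Theta^\eta
\]
for $g\in H$ and for $g=\gamma$. Both sides are continuous cocycles, so this holds for all $g\in G_L$. By \cite[\S3.3]{Tat}, the class of $\log\cyc$ in $H^1(G_L,\CC_5)$ is non-zero. Hence $\Theta^\eta$ has no terms of degree greater than one, and
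\begin{equation}\label{eq:class}
[\eta]=\theta(\eta)\,[\log\cyc],\qquad\text{where }\theta(\eta)=\sum_i\theta_i\,\eta(g_i).
\end{equation}

Take first $\eta=\frac15\log\cyc$. This is surjective and invariant under $c$. So $\eta(g_1)=\eta(g_2)=0$ and $\eta(g_0)$ is a unit, which gives the first two assertions.

For the last one we use the Jacobian of $y^2+y=x^5$. It has good reduction outside $5$ and CM by $\OO_M$, so its $5$-adic Tate module gives a character $\Psi:G_M\to\OO_L^\times$. Since $\OO_L^\times$ is generated by $1+\varpi^2\OO_L$ and roots of unity, we get a homomorphism
\[
\log\Psi:P\longrightarrow\varpi^2\OO_L=\bigoplus_{j=2}^5\ZZ_5\varpi^j .
\]
Let $\eta$ be the coefficient of $\varpi^5$. For a fourth root of unity $a\in\ZZ_5$, let $\sigma_a$ be the automorphism of $L$ with $\sigma_a\varpi=a\varpi$. Then
\[
4\varpi^5\eta=\sum_aa^{-1}\sigma_a\log\Psi .
\]
By the Hodge--Tate decomposition \cite[\S4]{Tat}, we have $[\sigma_a\log\Psi]=n_a[\log\cyc]$ with $n_a\in\{0,1\}$. The Weil pairing gives $n_a+n_{-a}=1$. Therefore
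\[
4\varpi^5\theta(\eta)=\sum_aa^{-1}n_a=\pm1\pm\sqrt{-1},
\]
which is a unit because it divides $2$. So $v(\theta(\eta))=-5/4$. Since $v(\theta_0)=-1$, it follows from \eqref{eq:class} that $\theta_1$ or $\theta_2$ has valuation at most $-5/4$. By \eqref{eq:theta}, equality holds.
\end{proof}

\begin{proof}[Proof of Lemma \ref{key}]
The group $\rho(G_M)$ is pro-$5$, so $\rho$ factors through $\Gal(\Omega/F)$. Put $A_i=\log\rho(g_i)\in\varpi^3M_d(\OO_E)$. Since $v(\varpi^3)=3/4>1/2$, the series $r(g)$, $W^{\pm1}$, $S$ and $\Theta$ converge at $A=(A_0,A_1,A_2)$ in $M_d(E\otimes_{\QQ_5}\CC_5)$. The convergence of $r(g)$ is uniform in $g$. Thus $g\mapsto r(g)(A)$ is a continuous homomorphism, and it equals $\rho$ because the two agree on the $g_i$.

By Proposition \ref{descent}, the columns of $W(A)$ form a basis of $\rho\otimes_{\QQ_5}\CC_5$ that is fixed by $H$. On this basis $\gamma$ acts by $S(A)\in M_d(E\otimes_{\QQ_5}L)$. So $\Theta(A)$ is the matrix of the Sen operator \cite{Sen}. By hypothesis, this operator vanishes on some factor of $E\otimes_{\QQ_5}\CC_5=\prod_{E\to\CC_5}\CC_5$. We use the corresponding embedding to regard $E$ as a subfield of $\CC_5$. It contains $L$, and
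\[
\Theta(A_0,A_1,A_2)=0\quad\text{in }M_d(E).
\]
Conjugating by $\rho(c)$ gives $\Theta(A_0,-A_1,-A_2)=0$. Call a word \emph{even} or \emph{odd} according to the parity of its total degree in $X_1$ and $X_2$. Then the even and odd parts of $\Theta$ vanish separately at $A$.

Write $A_i=\varpi^3B_i$, and let $\mathcal A\subset M_d(\OO_E)$ be the $\OO_E$-algebra generated by $B_0,B_1,B_2$. It is a finite $\OO_E$-module, and in particular it is closed. By \eqref{eq:theta} and Proposition \ref{linear}, the coefficients of the words in the $B_i$ in these two equations have the following valuations.
\[
\begin{array}{c|c}
\text{odd word}&\text{valuation}\\\hline
B_1&-1/2\\
B_2&\ge-1/2\\
\text{length}\ge2&\ge-1/4\\
&
\end{array}
\qquad\qquad
\begin{array}{c|c}
\text{even word}&\text{valuation}\\\hline
B_0&-1/4\\
B_0^2&\infty\\
B_iB_j\ \ (i,j\in\{1,2\})&\ge-1/4\\
\text{length}\ge3&\ge0
\end{array}
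\]
Dividing the odd equation by the coefficient of $B_1$, and the even equation by that of $B_0$, we find
\[
B_1\in\OO_EB_2+\varpi\mathcal A,\qquad B_0\in\sum_{i,j\in\{1,2\}}\OO_EB_iB_j+\varpi\mathcal A .
\]
Hence the algebra $\mathcal A/\varpi\mathcal A$ is generated by $B_2$. Nakayama's lemma gives $\mathcal A=\OO_E[B_2]$. So the matrices $\rho(g_i)=\exp A_i$ commute, and $\rho(G_M)$ is abelian.
\end{proof}

\section{Other levels}

Theorem \ref{main} does not cover the newforms in $S_{(k,1)}(\ps,1)$, whose component at $\ps$ is a twist of the Steinberg representation. Proposition \ref{family} and the proof of Corollary \ref{lattice} apply to such a form. However, it has only one refinement, so the proof of Proposition \ref{HT} does not. If its Galois representation is Hodge--Tate, then Lemma \ref{key} shows that the form has CM, which is incompatible with a Steinberg component. The Hodge--Tate property is therefore all that is missing for a proof that $S_{(k,1)}(\ps,1)=0$.

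At levels divisible by other primes, both Proposition \ref{cong} and Proposition \ref{free} would have to be replaced. The example of Moy and Specter shows that the conclusion must change as well.

\end{document}
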